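\documentclass{amsproc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\ff}{{\mathbb F}}
\newcommand{\aaa}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Qb}{\overline{\qq}}
\newcommand{\Ff}{{\mathcal F}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Tt}{{\mathcal T}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\MM}{{\bf M}}
\newcommand{\TT}{{\bf T}}
\newcommand{\res}{{\rm res}}
\newcommand{\End}{{\rm End}}
\newcommand{\tr}{{\rm tr}}

\begin{document}

\title[Strictness and complete reducibility]{Strictness and complete reducibility for the moduli of local systems on open varieties}
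\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 14D20, 14C30; Secondary 14F35, 53C26}

\keywords{Local system, Weight filtration, Harmonic bundle, Twistor structure, Quasiprojective variety}

\begin{abstract}
Consider a construction on local systems of any rank, built from the six operations. When the eigenvalues of the local monodromy of the output are fixed, each irreducible component of the closure of its graph is finitely covered by a product. The output depends only on one factor, and the eigenvalues of the local monodromy of the input depend only on the other. This proves Simpson's strictness conjecture, with two corrections which are shown to be necessary. For projective varieties it gives a nonabelian form of Poincar\'e's reducibility theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $U$ and $V$ be smooth quasiprojective complex varieties, and let $\Ff$ be a construction which makes local systems on $V$ out of local systems on $U$, by pullbacks, higher direct images, tensor products and duals. The moduli space of local systems is a nonabelian $H^1$. Simpson observed in \cite{weighttwo} that the eigenvalues of the local monodromy at infinity, or \emph{residues}, form its quotient of weight two. He worked this out in rank one, and conjectured that in every rank $\Ff$ should be strict, like a morphism of mixed Hodge structures \cite[Conjecture 7.1]{weighttwo}. This has two parts. The residues of $\Ff(L)$ should be determined by those of $L$. And if $\Ff(L_1)$ and $\Ff(L_2)$ have the same residues, there should be a local system $L_3$ with the residues of $L_1$ such that $\Ff(L_3)\cong\Ff(L_2)$.

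We obtain strictness from a stronger statement, Theorem \ref{main}. Fix the residues of $\Ff(L)$, and let $Y$ be an irreducible component of the closure of the resulting set of pairs $(L,\Ff(L))$. Then there is a finite surjective morphism
$$
F\times B\longrightarrow Y
$$
such that $\Ff(L)$ depends only on the point of $B$, and determines it up to finitely many choices, whereas the residues of $L$ depend only on the point of $F$. One finds $L_3$ by taking the first coordinate of $L_1$ and the second coordinate of $L_2$. There are no hypotheses on ranks, dimensions, irreducibility or local monodromy.

The conjecture does have to be corrected. It holds on each irreducible component separately, with a finite ambiguity in its first part, and the pair corresponding to $L_3$ must be allowed to lie in the closure of the graph. The rank one examples of \S\ref{sec-rankone} show that neither correction can be avoided.

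The splitting has content even when there is no boundary. For a morphism $V\to U$ of smooth projective varieties, it says that pullback of local systems is, on each irreducible component and up to finite morphisms, the projection of a product. For Picard varieties this is Poincar\'e's theorem.

The proof uses two realizations of the weights. In \S\ref{sec-frobenius} we let Frobenius act on the moduli spaces. It has weight two on the residues and weight one along their fibers, which gives infinitesimal strictness and forces several tensors to vanish. In \S\ref{sec-twistor} we use harmonic bundles to show that the weight one directions are quaternionic. Together these give a foliation complementary to the fibers of $\Ff$. The main point, in \S\ref{sec-general}, is that this foliation comes from an algebraic product. Its leaves are complete, transport along them preserves orders of growth at infinity, and a rationality property of the symplectic form makes the resulting monodromy finite.

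In rank one the loci we consider are torsion translates of subtori, by Simpson \cite{subspaces} and Budur--Wang \cite{BudurWang}. In higher rank the closest work is that of Bakker--Brunebarbe--Tsimerman \cite{BBT} \cite{Bakker}, who put functorial mixed twistor structures on the formal deformation spaces; see also Brylinski--Foth \cite{BrylinskiFoth} and Pridham \cite{Pridham}. The density of quasi-unipotent points is due to Esnault--Kerz \cite{EsnaultKerzQU}, and for absolute sets to \cite{BBT}. We know of no earlier global strictness or splitting theorem in higher rank. The method for producing Frobenius fixed points is that of de Jong \cite{deJong} and Drinfeld \cite{Drinfeld}, see also \cite{EsnaultKerz}. The quaternionic structure is Hitchin's \cite{Hitchin}, constructed for general local monodromy by Biquard--Boalch \cite{BiquardBoalch}. Verbitsky \cite{Verbitsky} showed that families of trianalytic subvarieties of a compact hyperk\"ahler manifold carry a flat connection, and our foliation is the analogue of his. The relation of the symplectic form to $K_2$ is in Fock--Goncharov \cite{FockGoncharov}.

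\section{Preliminary definitions}

\subsection{Moduli spaces and residues}
Let $U$ be smooth, connected and quasiprojective, with a compactification by a simple normal crossings divisor. Denote by $M(U,r)$ the affine moduli space of semisimple complex local systems of rank $r$. Every local system defines a point by semisimplification. The \emph{residue} $\res_U(L)$ is the list, indexed by the boundary components, of the eigenvalues of the local monodromy with their multiplicities. It is \emph{unimodular} if the eigenvalues have absolute value one, and \emph{torsion} if they are roots of unity. A \emph{torsion coset} in a torus is the translate of a subtorus by a point of finite order.

\subsection{Natural constructions}
A \emph{natural construction} $\Ff$ is a finite expression in a local system $L$ on $U$ and in constant sheaves, with values in $D^b_c(V,\cc)$. It may use $g^*$, $g^!$, $Rg_*$ and $Rg_!$ for morphisms $g$ of smooth quasiprojective varieties, direct sums, tensor products, Verdier duality, shifts, perverse cohomology and intermediate extension. When the cohomology sheaves of a complex are locally constant they agree, up to shift, with its perverse cohomology. So the Gauss--Manin local systems $R^ig_*L$ are included.

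Fix ranks $r$ and $s$. The \emph{graph} of $\Ff$ is the set
$$
\Gg\subset M(U,r)\times M(V,s)
$$
of pairs $(L,\Ff(L))$, for those semisimple $L$ such that $\Ff(L)$ is a local system of rank $s$. These $L$ make up a stratum in the sense of \cite[\S 7]{weighttwo}. The graph is constructible and defined over $\qq$ \cite{BudurWang}. Let $\Gg_\tau$ be the subset where $\res_V\Ff(L)=\tau$.

\begin{theorem}
\label{main}
Let $\Ff$ be a natural construction.

{\rm (1)} There are an integer $n\geq1$ and a finite set of Laurent monomials with the following property. For $(L,L')\in\Gg$, the $n$-th power of each eigenvalue in $\res_V(L')$ is the value of one of these monomials on the eigenvalues in $\res_U(L)$.

{\rm (2)} Let $\tau$ be arbitrary and let $Y$ be an irreducible component of the closure of $\Gg_\tau$. There are irreducible affine varieties $F$ and $B$ and a finite surjective morphism $F\times B\to Y$, such that $\res_U$ factors through $F$ and the projection to $M(V,s)$ factors through a quasi-finite morphism $B\to M(V,s)$.

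{\rm (3)} If $U$ is projective, then $B\to M(V,s)$ is finite.
\end{theorem}

Part (1) is proved in \S\ref{sub-weights}, and parts (2) and (3) in \S\ref{sub-proof} and \S\ref{sub-compact}.

\section{The rank one case}
\label{sec-rankone}

Suppose $r=s=1$ and $\Ff$ is a pullback. Then $Y$ is a translate of a torus. Deligne's strictness theorem \cite{HodgeII} says that the subtorus with trivial residues has the same image under $\Ff$ as the whole torus. We may take $B$ inside this subtorus, and for $F$ the identity component of the kernel. The following examples show what is lost on leaving this connected linear situation. In them $E$ is an elliptic curve and $p\in E$ has order two.

\subsection{Components}
Let $V=E-\{0,p\}$ and let $g:V\to U=\Gm$ have divisor $2(p)-2(0)$. Take $\Ff=g^*$. Let $L_1$ be trivial and let $L_2$ have monodromy $-1$. Both pullbacks have trivial residues, and $g^*L_2$ is nontrivial because $g$ is not a square. The only local system with the residues of $L_1$ is $L_1$ itself, so there is no $L_3$. Thus the second part of the conjecture fails as it was stated.

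For the first part, let $U$ be the quotient of $E\times E$ by $(x,y)\mapsto(-x,y+p)$. Let $g:U\to E/\pm1=\pp^1$ be the first projection, and let $V$ be the complement of the four branch points. The trivial local system and the one defined by the covering $E\times E$ both have direct images of rank one on $V$. Their local monodromies are $1$ and $-1$ respectively, although $U$ has no boundary.

\subsection{Closure}
Let $U=E\times\Gm$, $V=E$ and $\Ff(L)=L|_{E\times1}\oplus (H^0(U,L)\otimes\cc_E)$. The stratum $s=1$ consists of the nontrivial $L$, and is irreducible. Take $L_1$ nontrivial and pulled back from $E$, and $L_2$ nontrivial and pulled back from $\Gm$. The only candidate for $L_3$ is the trivial local system, which lies on the boundary of the stratum.

\section{Weights of Frobenius}
\label{sec-frobenius}

\subsection{Passing to curves}
\label{sub-curves}
For a smooth affine curve $C$, regard $M(C,r)$ as the $\zz$-scheme of $r$-dimensional determinants of $\pi_1(C)$ \cite{Chenevier} \cite{WangErickson}. It is affine of finite type, and its geometric points are the semisimple representations. Let $M^+(C,r)$ be the finite covering on which the eigenvalues at each puncture are ordered.

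Throughout, $\MM$ denotes a finite product of such spaces, and
$$
\res:\MM\to\TT=\Gm^N
$$
is the list of all the eigenvalues. We fix a projection $f:\MM\to\MM'$ onto some of the factors, and write $\res':\MM\to\TT'$ for the eigenvalues belonging to those factors. A subscript $t$ or $t'$ indicates a fiber of $\res$ or $\res'$.

By the Lefschetz theorem, choose affine curves $C_U\to U$ and $C_V\to V$ which are surjective on fundamental groups and meet every boundary component transversally, away from the crossings. Restriction embeds $M(U,r)$ and $M(V,s)$ as closed subvarieties of $M(C_U,r)$ and $M(C_V,s)$. Let $\Gg^+$ be the inverse image of $\Gg$ in $M^+(C_U,r)\times M^+(C_V,s)$.

Direct sum defines morphisms $M^+(C,r_1)\times M^+(C,r_2)\to M^+(C,r_1+r_2)$, with any chosen way of merging the orderings. They are finite, since the coefficients of a monic factor of a polynomial are integral over those of the polynomial. Call an irreducible subvariety $W\subset\MM$ \emph{simple} if all the local systems at its general point are irreducible. Every irreducible closed subvariety is the image of a simple one under a composition of direct sum maps.

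Suppose $W$ is simple. Let $T$, $T'$ and $W'$ be the closures of its images under $\res$, $\res'$ and $f$. Let $W^0\subset W$ be the dense open set where
\begin{enumerate}
\item[(i)] all the local systems $L_i$ are irreducible;
\item[(ii)] the centralizer of each local monodromy has its generic dimension;
\item[(iii)] $\res:W\to T$ is smooth.
\end{enumerate}
Let $\Tt$ be the relative tangent bundle of $W^0$ over $T$. By (ii), the local conjugacy classes are locally constant along the fibers of $\res$. Hence
\begin{equation}
\label{parabolic}
\Tt_w\subset\bigoplus_iH^1_{\rm par}(C_i,\End\,L_i),
\end{equation}
where $H^1_{\rm par}$ is the image of compactly supported cohomology. On the right there is the symplectic form of Goldman \cite{Goldman},
$$
\Omega(\eta,\eta')=\sum_i\int_{C_i}\tr(\eta_i\wedge\eta'_i).
$$
Write $\Omega'$ for the part of the sum belonging to $\MM'$.

\subsection{The Galois action}
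Let $k\subset\cc$ be a finitely generated field over which all our varieties, morphisms and punctures are defined, and let $\Gamma={\rm Gal}(\overline k/k)$. A determinant with values in a finite ring factors through a finite quotient of $\pi_1(C)$. So $\Gamma$ acts on $\MM(R)$, functorially in the finite ring $R$. On the ordered eigenvalues it acts by raising to the power given by the cyclotomic character. In particular the stabilizer of $x\in\MM(\overline\ff_\ell)$ acts on the completed local ring at $x$, and on the set $]x[\;\subset\MM(\overline\zz_\ell)$ of points reducing to $x$.

Say that a constructible subset $S\subset\MM_{\Qb}$ is \emph{arithmetic} if, for each embedding $\Qb\subset\Qb_\ell$, each $x$ and each $\gamma\in\Gamma$, some positive power of $\gamma$ preserves $S\,\cap\,]x[$. The set $\Gg^+$ is arithmetic, because the comparison between \'etale and topological sheaves commutes with our operations \cite[\S 6.1]{BBD}. The inverse image of a torsion coset under $\res$ is arithmetic too.

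This property is preserved by Boolean operations, and by inverse image under direct sum maps. It is preserved by closure, since the Zariski closure of a constructible set is its $\ell$-adic closure. If $W$ is closed and arithmetic, a power of $\gamma$ preserves the completion at $x$ of its integral model, because that completion is reduced and flat. A further power preserves each of the finitely many branches. So the irreducible components of $W$ are arithmetic. For simple $W$ the complement $W-W^0$ is arithmetic as well, since (i)--(iii) are invariant conditions.

Given $x$ with $\ell$ odd, spread out the curves and choose a closed point of good reduction whose residue characteristic is prime to $\ell$ and to the orders of the monodromy groups of $x$. Deformations of $x$ then factor through the quotient of $\pi_1$ prime to that characteristic, so they live on the reduced curves. A \emph{Frobenius at $x$} is a positive power $\varphi\in\Gamma$ of a lift of Frobenius which fixes $x$. We normalize it to act on $\TT$ by $t\mapsto t^q$, and replace it by a power whenever convenient.

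We use two theorems about a smooth curve over a finite field $\ff_q$ of characteristic different from $\ell$.

\emph{Finiteness} (de Jong's conjecture \cite{deJong}, proved by Gaitsgory \cite{Gaitsgory} for odd $\ell$). A continuous representation of the arithmetic fundamental group over a local field of characteristic $\ell$, which is geometrically absolutely irreducible, has finite geometric image.

\emph{Purity} (Lafforgue \cite{Lafforgue}, Deligne \cite{WeilII}). If an irreducible $\Qb_\ell$-local system $L$ on the geometric curve is fixed by Frobenius, the eigenvalues of Frobenius on $H^1_{\rm par}(\End\,L)$ have absolute value $q^{1/2}$.

\subsection{Fixed points}

\begin{lemma}
\label{isolated}
The fixed scheme of $\varphi$ in ${\rm Spec}\,\widehat\Oo_{\MM,x}/\ell$ has dimension zero.
\end{lemma}
\begin{proof}
Otherwise it has a nonconstant point with values in $\ff[[s]]$, for a finite field $\ff$. This gives continuous semisimple representations over a finite extension of $\ff((s))$, fixed by $\varphi$. Their absolutely irreducible constituents are fixed by a power of $\varphi$, so they extend to the arithmetic fundamental group over a finite extension of $\ff_q$. They therefore have finite image. Then the characteristic polynomials are constant, and so is the point.
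\end{proof}

\begin{lemma}
\label{dense}
Let $W$ be irreducible, closed and arithmetic. Every nonempty open subset defined over $\Qb$ contains a $\Qb_\ell$-point fixed by a Frobenius, for some $\ell$. The closure $T$ of $\res(W)$ is a torsion coset.
\end{lemma}
\begin{proof}
Take $\ell$ large, and a smooth closed point $x$ of a model of the open subset. The completed local ring is $\Oo[[y_1,\ldots,y_d]]$ with $\Oo$ finite over $\zz_\ell$. The fixed scheme is cut out by $d$ equations and is finite modulo $\ell$, so it has a point in characteristic zero. The residue of such a point satisfies $t^q=t$. Thus torsion points are dense in $T$, and $T$ is a torsion coset by Laurent's theorem \cite{Laurent}.
\end{proof}

\begin{proposition}
\label{equidim}
Let $W$ be irreducible, closed and arithmetic, and let $p$ be any of $f$, $\res$, $\res'$ and $(f,\res)$. Every irreducible component of every nonempty fiber of $p|_W$ has dimension $\dim W-\dim p(W)$. In particular $W$ and its normalization map openly to $T$ in the Euclidean topology.
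\end{proposition}
\begin{proof}
Let $n=\dim p(W)$, and suppose that a component $Y$ of the fiber over $y$ has codimension $c<n$. We may take $y$ algebraic and reduce modulo a large prime $\ell$. Keeping the notation, $W$ and $Y$ are now geometrically integral over a finite field $\ff$. Let $\mathfrak m$ be the maximal ideal of the local ring at $y$ of the target of $p$ on $\MM$, and let $(\Oo,\mathfrak p)$ be the local ring of $W$ along $Y$.

Choose a divisorial valuation $v$ of $\ff(W)$ with center $Y$. Its restriction to the function field of $p(W)$ has a residue field of transcendence degree at least $n-1$. So there are $a_0,\ldots,a_{n-1}\in\mathfrak m$, of the same finite value, such that the residues of the $a_i/a_0$ for $i\geq1$ are algebraically independent. Adding generators of a high power of $\mathfrak m$ gives an $\mathfrak m$-primary ideal $I=(a_0,\ldots,a_m)$ with $v(I)=v(a_0)$. Let $J$ be the kernel of
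$$
\ff(Y)[X_0,\ldots,X_m]\longrightarrow\bigoplus_{d\geq0}I^d\Oo/\mathfrak pI^d\Oo,\qquad X_i\mapsto a_i .
$$
It defines the closed fiber of a blow-up of ${\rm Spec}\,\Oo$, which has dimension at most $c-1$. The residues of the $a_i/a_0$ give a point of this fiber of transcendence degree at least $n-1$ over $\ff$. Hence $J$ is not defined over $\ff$. Some coefficient $g\in\ff(Y)$ of the reduced echelon basis of a graded piece of $J$ is therefore nonconstant. Write $g=g_0^{\ell^e}$ with $dg_0\neq0$.

Choose a smooth closed point $x\in Y$, on no other component of the fiber, where $g_0$ is regular and $dg_0$ does not vanish. A suitable Frobenius $\varphi$ at $x$ preserves the completions of $W$ and $Y$. It also acts trivially modulo $\mathfrak mI$, since the quotient ring is finite. So it preserves the extension of $J$ to the fraction field of $\widehat\Oo_{Y,x}$, acting on the coefficients and fixing the $X_i$. By uniqueness of the echelon basis it fixes $g$, hence $g_0$. As $g_0-g_0(x)$ is a local coordinate, the fixed scheme in the completion of $Y$ is cut out by $\dim Y-1$ equations. This contradicts Lemma \ref{isolated}.

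The last assertion follows from Remmert's open mapping theorem, because $T$ is smooth.
\end{proof}

\subsection{Weights one and two}
\label{sub-weights}
An algebraic function or tensor on $W^0$, defined over $\Qb$, is \emph{Galois invariant} if on each $W^0\,\cap\,]x[$ it is preserved by the elements of $\Gamma$ which preserve $W\,\cap\,]x[$.

\begin{lemma}
\label{weights}
Let $W$ be closed, simple and arithmetic.

{\rm (a)} At a general point, $\ker df$ maps onto $\ker({\rm Lie}\,T\to{\rm Lie}\,T')$.

{\rm (b)} A Galois invariant function is constant, and a Galois invariant tensor $\bigwedge^2\Tt\to\Tt$ is zero.
\end{lemma}
\begin{proof}
By Lemma \ref{dense} we can test these statements at Frobenius fixed points $w\in W^0$. In the sequence
$$
0\to\Tt_w\to T_wW\to{\rm Lie}\,T\to0
$$
the eigenvalues of $d\varphi$ have absolute value $q^{1/2}$ on the left, and equal $q$ on the right. Lift a vector of $\ker({\rm Lie}\,T\to{\rm Lie}\,T')$ to an eigenvector $\eta$ with eigenvalue $q$. It is tangent to a fiber of the smooth map $\res':W^0\to T'$, along which the local conjugacy classes in $\MM'$ are locally constant. So $df(\eta)$ lies in parabolic cohomology, where $q$ is not an eigenvalue. Thus $df(\eta)=0$, proving (a). For (b), there is no eigenvalue $1$ on $T_w^*W$ or on ${\rm Hom}(\bigwedge^2\Tt_w,\Tt_w)$.
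\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
By noetherian induction, $\Gg^+$ is a finite union of \emph{pieces}, each open and dense in an irreducible closed arithmetic subvariety. Lift such a subvariety to a simple one $W$. Apply Lemma \ref{weights}(a) to the projection onto the factors coming from $U$, which is generically finite on $W$. We find that the torsion coset $T$ is finite over its projection to the eigenvalues on $C_U$. A power of each coordinate on $T$ is therefore a monomial in those eigenvalues.
\end{proof}

\section{The twistor property}
\label{sec-twistor}

\subsection{Harmonic metrics}
Let $\MM^u\subset\MM(\cc)$ be the closed subset with unimodular residues. A semisimple local system $(L,\nabla)$ on $C$ with unimodular residues has a harmonic metric $h$ of finite energy. This metric minimizes energy and is unique up to automorphisms. Conversely, a local system with a harmonic metric of finite energy is semisimple. These are the tame harmonic bundles whose Higgs fields have nilpotent residues \cite{hbnc} \cite{Corlette} \cite{Mochizuki}.

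Write $\nabla=d_h+\psi$, with $d_h$ unitary and $\psi=\theta+\theta^\dagger$ hermitian. For $\lambda=e^{i\alpha}$ put $R_\lambda=\cos\alpha+(\sin\alpha)\ast$, acting on one-forms. The connection
$$
\nabla_\lambda=d_h+R_\lambda\psi=d_h+\lambda^{-1}\theta+\lambda\theta^\dagger
$$
is flat and $h$ is harmonic for it. It is the value at $\lambda$ of the preferred section through $L$. The resulting local system $L_\lambda$ has constituents of the same ranks as $L$, and the same local conjugacy classes \cite{hbnc}. So we get an action of the circle on $\MM^u$, which commutes with $\res$, with $f$ and with direct sums.

Choose traces generating the coordinate ring of $M(C,r)_\cc$, and let $\|L\|$ be two plus the largest of their absolute values. Choose a compact subsurface $C_0$ whose complement is a union of punctured discs, and put $\epsilon(L)=\|\psi\|_{L^2(C_0)}$. On $\MM$ we add these functions over the factors.

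\begin{lemma}
\label{bounds}
The circle action and $\epsilon$ are continuous on $\MM^u$, and for some $c>0$,
$$
c^{-1}\log\|L\|\leq1+\epsilon(L)\leq c\log\|L\| .
$$
For a trace function $g$ and a closed $\End\,L$-valued one-form $\eta$, we have $|dg(\eta)|\leq c_g(L)\|\eta\|_{L^2}$, where $c_g$ is locally bounded on $\MM^u$.
\end{lemma}
\begin{proof}
We first bound the energy. The least norm of a representation in a closed conjugacy class is a locally bounded semialgebraic function on the moduli space. So we may assume that the generators and their inverses have norm at most $\|L\|^c$. At a puncture, put the local monodromy in upper triangular form by a unitary change of basis. Conjugation by ${\rm diag}(e^y,e^{2y},\ldots,e^{ry})$ brings it within $O(\|L\|^ce^{-y})$ of a unitary matrix. If $u\geq0$ is the axial coordinate on the cylindrical end, take $y=c\log\|L\|+\log(1+u)$ and interpolate geodesically around each circle. This gives a metric of bounded energy on the end. Geodesic interpolation extends it over $C_0$ with Lipschitz constant $O(\log\|L\|)$. Hence the harmonic metric has $\|\psi\|_{L^2(C)}=O(\log\|L\|)$.

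The Bochner inequality bounds $|\psi|$ on compact subsets of the interior of $C_0$ by a multiple of $\epsilon$. This bounds parallel transport along loops there, and gives the other inequality. The derivative $dg(\eta)$ is the integral around a loop of the trace of $\eta$ times the holonomy. Averaging over an annulus and using Cauchy--Schwarz gives the last assertion.

If $L_n\to L$ in $\MM^u$, the energies are bounded. By interior estimates, a subsequence of the harmonic bundles converges smoothly on compact sets, after gauge transformation. The limit has finite energy and the same traces as $L$, so it is the harmonic bundle of $L$. This proves continuity.
\end{proof}

\subsection{The quaternionic structure}
Let $N$ be the smooth variety of irreducible local systems with given unimodular local conjugacy classes, or a product of such varieties. Its tangent space $H^1_{\rm par}(C,\End\,L)$ is identified with the space of $L^2$ harmonic one-forms \cite[\S 6.2]{Sabbah}. The harmonic representative of a closed form with compact support differs from it by an element of $\overline{\nabla C^\infty_c}$, the closure being taken in $L^2$. Write $\|\eta\|$ for the $L^2$ norm of the harmonic representative.

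Decompose a form as $\eta=\eta^-+\eta^+$, into skew-hermitian and hermitian parts. The antilinear operator $j\eta=\ast\eta^\dagger=\ast(\eta^+-\eta^-)$ preserves harmonic forms and their norms, and
\begin{equation}
\label{positive}
j^2=-1,\qquad\Omega(\eta,j\eta)=\|\eta\|^2 .
\end{equation}

\begin{lemma}
\label{derivative}
The map $L\mapsto L_\lambda$ is differentiable on $N$, and its derivative on harmonic forms is the isometry $\eta\mapsto\eta^-+R_\lambda\eta^+$. Along a smooth path in $N$, the change in $\epsilon$ is at most a fixed multiple of the $L^2$ length.
\end{lemma}
\begin{proof}
This is Hitchin's calculation, and we need only check the behavior at the punctures. Realize $N$ near $L$ by a smooth family of connections $\nabla_s$, equal to $\nabla$ for $s=0$ and outside a compact subsurface $C_1$. Write their harmonic metrics as $he^{u_s}$, with $\tr\,u_s=0$ at a base point. By irreducibility and the proof of Lemma \ref{bounds}, $u_s\to0$ smoothly on compact sets. On each end $|u_s|$ is the distance between two harmonic maps of finite energy, so it is subharmonic with finite Dirichlet integral. Hence $m_s=\sup|u_s|$ is attained on $C_1$.

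By elliptic estimates, any sequence $s\to0$ has a subsequence along which $(s,u_s)/(|s|+m_s)$ converges to a nonzero pair $(\dot s,u)$. Here $u$ is bounded and solves the linearized equation: for $\eta_1=\dot\nabla-\frac12\nabla u$, the hermitian part of $\nabla^*\eta_1$ vanishes. Harmonicity of $h$ gives
\begin{equation}
\label{laplace}
\nabla^*\nabla=d_h^*d_h+({\rm ad}\,\psi)^*({\rm ad}\,\psi)
\end{equation}
on sections of $\End\,L$. If $u$ is a bounded solution of the homogeneous equation, then $|u|^2$ is subharmonic, hence constant. So $u$ is flat, and by our normalization it is zero. It follows that $m_s=O(|s|)$ and that $u$ is a linear function of $\dot s$. Thus $u_s$ is differentiable at $0$. In a gauge where the metric is constant, the connection has derivative $\eta_1$.

Let $\eta$ be the harmonic representative of $\dot\nabla$. Cutoff functions with Dirichlet integrals tending to zero show that $\nabla u$, and hence $\eta_1-\eta$, lies in $\overline{\nabla C_c^\infty}$. By \eqref{laplace}, the images of hermitian and of skew-hermitian sections in this space are orthogonal for the real inner product. As $\eta_1-\eta$ is orthogonal to the former, it equals $\nabla v$ for a skew-hermitian $v$. After a unitary gauge transformation, $(d_h,\psi)$ therefore has derivative $(\eta^-,\eta^+)$. This proves the assertion about $\epsilon$.

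The derivative of $\nabla_\lambda$ is now the closed $L^2$ form $\eta^-+R_\lambda\eta^+$. It is also coclosed. Indeed the hermitian part of that condition is the linearized harmonic metric equation. The skew-hermitian part is $d_h^*\eta^-+({\rm ad}\,\psi)^*\eta^+=0$, which is unchanged when $\psi$ and $\eta^+$ are rotated together.
\end{proof}

\begin{corollary}
\label{quaternionic}
Let $t$ be unimodular and let $Z\subset\MM_t$ be a closed algebraic subset invariant under the circle. At a smooth point near which $Z$ lies in some $N$, the tangent space of $Z$ is stable under $j$. Every irreducible component of $Z$ has even dimension.
\end{corollary}
\begin{proof}
For $\lambda=e^{i\alpha}$ near $1$, the derivative in Lemma \ref{derivative} carries the tangent space onto another tangent space of $Z$. Multiplication by $i$ on the latter pulls back to
$$
\eta\mapsto iR_\lambda\eta^++iR_\lambda^{-1}\eta^-=(\cos\alpha)\,i\eta+(\sin\alpha)\,ij\eta .
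$$
This proves stability under $j$, which implies even dimension. For an arbitrary component, take the inverse image of $Z$ under a direct sum map for which that component lifts to a simple one, and use a general point of the lift.
\end{proof}

\subsection{Special subvarieties}
An arithmetic set is \emph{special} if its points with torsion residues form a subset invariant under the circle. This is preserved by Boolean operations and by inverse image under direct sum maps. It holds for the inverse image of a torsion coset.

\begin{lemma}
\label{closure}
If $S$ is special and $W$ is an irreducible component of its closure, then $W\cap\MM^u$ is invariant under the circle. In particular $W$ is special.
\end{lemma}
\begin{proof}
Choose a dense open subset $W^1\subset W$ contained in $S$ and meeting no other component. If $w\in W^1$ has torsion residues, then $w_\lambda\in W$ for $\lambda$ near $1$, hence for all $\lambda$ by real analyticity. The map $W\to T$ is open, general torsion points are dense among the unimodular points of $T$, and $W^1$ is dense in a general fiber. So these $w$ are dense in $W\cap\MM^u$. We conclude by continuity.
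\end{proof}

\begin{proposition}
\label{graph}
The graph $\Gg^+$ is special.
\end{proposition}
\begin{proof}
We use the following results of Sabbah and Mochizuki \cite{Sabbah} \cite{Mochizuki} \cite{MTM}. A semisimple local system on $U$ has a tame purely imaginary pluriharmonic metric, and this harmonic bundle defines an algebraic mixed twistor $\Dd$-module. Our operations lift to the bounded derived categories of such modules, compatibly with taking the fiber at $\lambda=1$ \cite[Chapter 14]{MTM}. An object whose fiber is a local system is a variation of mixed twistor structure, and its weight graded pieces come from harmonic bundles.

A rotation of the $\lambda$-line fixes $0$ and commutes with the antipodal involution. By transport of structure it acts on mixed twistor $\Dd$-modules, compatibly with the operations. So the operations commute with taking the fiber at every $\lambda$ of absolute value one.

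Now let $(L,L')\in\Gg$ have torsion residues. The pluriharmonic metric on $L$ restricts to the finite energy metric on $C_U$, and rotating its Higgs field extends each $L_\lambda$ to $U$. By the above there is a harmonic bundle $E$ on $V$, the sum of the graded pieces, such that $\Ff(L_\lambda)$ is a local system with the same composition factors as $E_\lambda$. It is tame because its flat connection has regular singularities.

It remains to see that $E$ has finite energy on $C_V$. Let $\beta$ be an eigenvalue of the residue of its Higgs field, with parabolic weight $a$. The corresponding eigenvalue for the $\lambda$-connection is the section of weight two
$$
\beta-a\lambda-\overline\beta\lambda^2
$$
of \cite[\S 2.1.7]{Mochizuki} and \cite{weighttwo}. For $|\lambda|=1$ the eigenvalue of the monodromy therefore has absolute value $\exp(\pm4\pi\,{\rm Im}(\beta/\lambda))$. By Theorem \ref{main}(1) it is a root of unity for every such $\lambda$, so $\beta=0$. Thus $E$ gives the finite energy metric on $L'|_{C_V}$, and $(L_\lambda,L'_\lambda)\in\Gg$.
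\end{proof}

\subsection{The horizontal foliation}

\begin{proposition}
\label{foliation}
Let $W$ be closed, simple and special.

{\rm (a)} The form $\Omega$ is nondegenerate on $\Tt$. There is an $\Omega$-orthogonal decomposition of algebraic vector bundles $\Tt=K\oplus H$ with $K=\ker df\cap\Tt$, and $f^*\Omega'$ is nondegenerate on $H$.

{\rm (b)} There is a constant $c$ such that $\|\eta\|\leq c\|df(\eta)\|$ for $\eta\in H_w$, at every $w\in W^0\cap\MM^u$.

{\rm (c)} The distribution $H$ is integrable, and $\ker d\,\res'=\ker df\oplus H$ on $W^0$.

{\rm (d)} Outside finitely many proper torsion cosets of $T$, the complement of $W^0_t$ in $W_t$ has codimension at least two.
\end{proposition}
\begin{proof}
At unimodular points $\Tt$ is stable under $j$, so $\Omega$ is nondegenerate there by \eqref{positive}. The Galois group multiplies $\Omega$ and $f^*\Omega'$ by the same character, since both are cup products. So the closure of the degeneracy locus is arithmetic. If this locus were nonempty, it would contain a point with torsion residues by Lemma \ref{dense}. Thus it is empty.

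Define an endomorphism $A$ of $\Tt$ by $\Omega(A\eta,\eta')=\Omega'(df(\eta),df(\eta'))$. It is symmetric for $\Omega$ and Galois invariant. By Lemma \ref{weights}(b) its characteristic polynomial is constant. At unimodular points $df$ commutes with $j$, so $A=(df)^*df$ for the $L^2$ metrics. These points are Zariski dense. Hence $A$ is diagonalizable everywhere, with constant nonnegative eigenvalues. Put $K=\ker A$ and $H={\rm im}\,A$. The inclusion $\ker df\cap\Tt\subset K$ is an equality on a dense set, hence everywhere by semicontinuity. This gives (a), and the least positive eigenvalue gives (b).

The curvature $(\eta,\eta')\mapsto{\rm pr}_K[{\rm pr}_H\eta,{\rm pr}_H\eta']$ is a Galois invariant tensor, so it vanishes by Lemma \ref{weights}(b). The sum $\ker df+H$ is direct and lies in $\ker d\,\res'$. Equality holds generically by Lemma \ref{weights}(a), and everywhere by semicontinuity. This is (c).

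For (d), first take $t$ general and unimodular. Conditions (i) and (ii) are invariant under the circle. Where they hold, $W_t$ lies locally in some $N$, and (iii) says that the reduced variety $W_t$ is smooth. By Gau--Lipman \cite{GauLipman}, an ambient homeomorphism which is differentiable, with differentiable inverse, preserves the multiplicity of an analytic set. So (iii) is invariant there as well. By Corollary \ref{quaternionic}, both $W_t$ and $W_t-W_t^0$ have components of even dimension. Hence the components of $W-W^0$ which dominate $T$ have codimension at least two. They are arithmetic, so by Proposition \ref{equidim} they meet every fiber in codimension at least two. The other components lie over proper torsion cosets by Lemma \ref{dense}.
\end{proof}

Let $e$ be the rank of $H$. By (c), near each point of $W^0$ there are analytic coordinates
\begin{equation}
\label{coordinates}
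(x,z,t'),\qquad z=(z_1,\ldots,z_e),
\end{equation}
such that $H$ is spanned by the $\partial/\partial z_i$, the map $\res'$ is $t'$, and $f$ is an immersion of the variables $(z,t')$, independent of $x$.

\section{The general case}
\label{sec-general}

In \S\S\ref{sub-fields}--\ref{sub-leaves}, $W$ is closed, simple and special, and $W^\nu$ is its normalization.

\subsection{Horizontal vector fields}
\label{sub-fields}
For $b\in\Oo(\MM')$, let $\xi_b$ be the section of $H$ such that
$$
\Omega'(df(\xi_b),df(\eta))=db(df(\eta))\qquad(\eta\in H).
$$
It lifts the Hamiltonian vector field of $b$ along the fibers of $W'\to T'$. In the coordinates \eqref{coordinates} its coefficients are independent of $x$. The $\xi_b$ span $H$ at every point of $W^0$.

\begin{proposition}
\label{regular}
Each $\xi_b$ is a derivation of $\Oo(W^\nu)$.
\end{proposition}
\begin{proof}
At a unimodular point take $\eta=j\xi_b$. By \eqref{positive} and Lemma \ref{bounds}, $\|df(\xi_b)\|$ is bounded on bounded subsets of $W^0\cap\MM^u$. By Proposition \ref{foliation}(b), so is $\|\xi_b\|$. By Lemma \ref{bounds} again, so is the derivative along $\xi_b$ of each affine coordinate of $\MM$.

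By normality, $\xi_b$ is regular on $W^\nu$ away from the cosets in Proposition \ref{foliation}(d). Suppose that $g\in\Oo(W^\nu)$ and that $\xi_bg$ has a pole along a prime divisor $D$. Then $D$ lies over a component of $W-W^0$, so it dominates a torsion coset. Choose $y\in D$ with torsion residues, at which $1/\xi_bg$ is regular and zero. Since $W^\nu\to T$ is open, there are points $y_n\to y$ whose residues $t_n$ are unimodular and outside the exceptional cosets.

The field $\xi_b$ is regular near $W^\nu_{t_n}$ and tangent to it, and $W^0_{t_n}$ is dense in this fiber. So on a fixed ball about the image of $y$, its speed in the affine coordinates of $\MM$ is bounded independently of $n$. As $W^\nu\to\MM$ is proper, its complex flow from $y_n$ exists on a disc of fixed radius and stays in a fixed compact set. Cauchy's inequality bounds $(\xi_bg)(y_n)$, a contradiction.
\end{proof}

\subsection{Rationality of the symplectic form}
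Call a rational $p$-form on an irreducible complex variety \emph{rationally logarithmic} if it is a $\qq$-linear combination of forms $d\log a_1\wedge\cdots\wedge d\log a_p$, with the $a_i$ algebraic over the function field. Such a form has at most logarithmic poles along every divisor. Products, residues and restrictions to general fibers are again rationally logarithmic. Taking norms, a one-form of this kind is a rational multiple of $d\log u$ for a rational function $u$.

\begin{lemma}
\label{dlog}
The restriction of $\Omega$ to an irreducible subvariety $Z\subset N$ is rationally logarithmic.
\end{lemma}
\begin{proof}
We may treat one curve at a time. Let $\Lambda$ be an algebraic closure of $\cc(Z)$. The generic local system is a representation into $GL_r(\Lambda)$, whose boundary monodromies are conjugate to constant matrices. The product of their determinants is $1$, and every element of $SL_r(\cc)$ is a commutator. So we can glue on a surface carrying a constant local system with the same boundary monodromies, and obtain a representation of a closed surface group. This extends compactly supported deformations by zero, so it does not change $\Omega$.

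By the cup product formula, $\Omega$ is now, up to a rational factor, the image of the fundamental class under
$$
H_2(GL(\Lambda),\zz)\to\Omega^2_{\Lambda/\cc},\qquad[g|h]\mapsto\tr(g^{-1}dg\wedge dh\,h^{-1}).
$$
For the stable linear group, $H_2(GL(\Lambda),\zz)=K_2(\Lambda)\oplus\bigwedge^2\Lambda^\times$. As $K_2$ of a field is generated by symbols \cite{Milnor}, this group is generated by the classes of pairs of diagonal matrices. On such a class the formula gives an integral combination of forms $d\log a\wedge d\log b$.
\end{proof}

\subsection{A generic residue}
Choose a point $w\in W(\cc)$ which is generic over $\Qb$ and has unimodular residue $t$. This is possible because a proper subvariety of $T$ meets the unimodular locus in a set of measure zero. Let $k'$ be the algebraic closure of $\qq(t')$, where $t'=\res'(w)$. Let $Z$ be the connected component of $W^\nu_t$ containing $w$; it is normal. The closure $Z'$ of $f(Z)$ has dimension $e=\dim W'-\dim T'$. So it is a component of $W'_{t'}$, and is defined over $k'$.

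Choose a smooth dense affine open subset $S\subset Z'$, defined over $k'$, on which the local systems are irreducible with constant local conjugacy classes and $\Omega'$ is nondegenerate. It contains $f(w)$. Let $Z_S\subset Z$ be its inverse image. By Proposition \ref{regular}, vector fields on $S$ have regular horizontal lifts to $Z_S$. These define a flat connection on $Z_S\to S$.

\begin{proposition}
\label{generic}
There is a finite \'etale covering $\widetilde S\to S$, defined over $k'$, such that $Z_S\times_S\widetilde S$ is algebraically isomorphic to a product $F_t\times\widetilde S$, with $H$ tangent to the second factor.
\end{proposition}
\begin{proof}
\emph{Completeness.} Take a relatively compact coordinate ball in $S$, with coordinates $z$. The $L^2$ norms of the $\partial/\partial z_i$ are bounded on it. By Proposition \ref{foliation}(b) and Lemma \ref{derivative}, $\epsilon$ changes by at most a constant along the horizontal lift of a radial segment, so long as the lift stays in $W^0$. The constant does not depend on the starting point. A lift starting in $W^0$ is real analytic, so it leaves $W^0$ only at isolated times. By continuity the bound holds for these lifts, and then for all lifts. Since $\epsilon$ is proper, the lifts exist over the whole ball. Thus $Z_S\to S$ is a flat holomorphic fiber bundle, and in the resulting trivialization
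\begin{equation}
\label{distortion}
|\epsilon(x,z)-\epsilon(x,0)|\leq c .
\end{equation}

\emph{Growth.} Let $F_t$ be the fiber over the center of the ball, and let $g\in\Oo(Z_S)$. By \eqref{distortion} and Lemma \ref{bounds}, there is $m$ such that $|g(x,z)|=O(\|(x,0)\|^m)$ uniformly in $z$. By Cauchy's inequality, all the derivatives $\partial_z^\alpha g(x,0)$ have growth of order at most this same $m$. Holomorphic functions of bounded order of growth on an affine variety form a finite dimensional space. Taking a very general center, we see that $g$ and its horizontal derivatives span a finite dimensional space over $\cc(S)$.

So over a dense open subset $S^\circ$, the coordinate ring of $Z_S$ is generated by a coherent subsheaf stable under the connection. Let $G$ be its differential Galois group, at a general base point. It is a linear algebraic group acting faithfully on $F_t$, and our bundle with its connection is associated to a $G$-torsor with connection. The form $\Omega$ is closed and $H$ is orthogonal to the fibers. Hence the restriction of $\Omega$ to the fibers is horizontal, and $G$ preserves its restriction $\Omega_F$ to $F_t$.

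\emph{Finiteness of $G$.} After a finite \'etale covering we may assume that $G$ is connected. Treating each component separately, we may assume that $F_t$ is irreducible. The form $\Omega_F$ is rationally logarithmic by Lemma \ref{dlog}. It is regular and symplectic on $F_t\cap W^0$, whose complement has codimension at least two.

If $G$ contained an additive group, $F_t$ would contain a smooth open cylinder $\aaa^1\times F_0$. The top power of $\Omega_F$ would be a nonzero regular form of top degree on it, with at most a simple pole along $\infty\times F_0$. There is no such form. Thus $G$ is a torus.

Shrinking $S^\circ$, trivialize the torsor. The bundle becomes $F_t\times S^\circ$, with a connection form $\sum\beta_iv_i$. Here the $v_i$ are the vector fields given by a basis of cocharacters, and the $\beta_i$ are closed one-forms on $S^\circ$. Put $\mu_i=\iota_{v_i}\Omega_F$. Orthogonality of $H$ to the fibers says that
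\begin{equation}
\label{mixed}
\Omega=\Omega_F+\sum_i\beta_i\wedge\mu_i+\Omega_2,
\end{equation}
where $\Omega_2$ involves only differentials on $S^\circ$.

The variety $F_t$ is equivariantly birational to a product of $G$ and another variety. In such a product $\mu_i$ is the residue of the invariant form $\Omega_F$ along the zero divisor of the $i$-th coordinate of $G$. So $\mu_i$ is a rational multiple of $d\log u_i$, for a rational function $u_i$. The $\mu_i$ are linearly independent because $\Omega_F$ is nondegenerate. Hence, as $D$ runs over the prime divisors of a smooth projective model of $F_t$, the vectors $({\rm Res}_D\,\mu_i)_i$ span $\qq^{\dim G}$.

Take the residue of \eqref{mixed} along $D\times S^\circ$ and restrict it to $\{y\}\times S^\circ$, for general $y\in D$. Up to sign we get $\sum_i({\rm Res}_D\,\mu_i)\beta_i$. This form is therefore rationally logarithmic, and so is each $\beta_i$. Thus the connection has algebraic solutions, and the torus $G$ is trivial.

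\emph{Conclusion.} The original $G$ is finite, so the bundle is algebraically trivial over the covering of $S^\circ$ defined by the kernel of its monodromy. By completeness the monodromy factors through $\pi_1(S)$. The covering therefore extends to a finite \'etale covering $\widetilde S$ of $S$, which descends to the algebraically closed field $k'$. The trivialization extends holomorphically. A birational biholomorphic map between normal varieties is an algebraic isomorphism.
\end{proof}

\subsection{All the leaves}
\label{sub-leaves}
The next statement concerns every point of $W^0$, whether or not its residue is unimodular.

\begin{corollary}
\label{leaves}
{\rm (a)} The Zariski closure of every leaf of $H$ has dimension $e$.

{\rm (b)} Let $g\in\Oo(\MM)$. In any coordinates \eqref{coordinates}, and for any fixed $t'$, the function $g$ is a finite sum $\sum_i a_i(x)b_i(z)$.
\end{corollary}
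\begin{proof}
We may take $g$, and the functions $b$ defining the $\xi_b$, to be defined over $\Qb$. Call $\xi_{b_1}\cdots\xi_{b_n}g$, for $n\geq0$, the \emph{horizontal derivatives} of $g$.

The rank of the restriction of the polynomials of degree at most $m$ to the leaf through a point is the rank of the matrix of their horizontal derivatives at that point. This rank is largest at the generic point $w$. There it is $O(m^e)$, since the leaf through $w$ is algebraic by Proposition \ref{generic}. This proves (a).

On $F_t\times\widetilde S$ write $g=\sum a_ib_i$, with the $b_i\in\Oo(\widetilde S)$ defined over $k'$. The covering, the $b_i$ and the Hamiltonian vector fields are all defined over one finite extension of $\Qb(t')$. So the values at $w$ of the horizontal derivatives of $g$ are linear combinations of finitely many numbers, with coefficients in one finite extension of $\Qb(f(w))$. As $w$ is generic, the horizontal derivatives span a space of some finite dimension $n$ over $\Qb(W')$.

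Any $n+1$ of them are therefore linearly dependent on a general fiber of $f$. By continuity they are linearly dependent, as functions of $x$, for every value of $(z,t')$. The Taylor coefficients of $g$ with respect to $z$ are linear combinations of these functions, so they span a finite dimensional space. This is (b).
\end{proof}

\subsection{Proof of Theorem \ref{main}(2)}
\label{sub-proof}
Let $f$ be the projection to the factors coming from $V$. We are free to replace $Y$ by a variety finite and surjective over it. First lift it to a component of the closure of $\Gg^+_{t'}$, for some $t'$. Its generic point lies in one of the pieces of $\Gg^+$. By Proposition \ref{graph} and Lemma \ref{closure}, the pieces can be chosen to have special closures. So $Y$ is a component of $W_{t'}$, for an irreducible closed special $W$.

Let $T_Y$ be the closure of $\res(Y)$. Intersect $W$ with the inverse image of the smallest torsion coset containing $T_Y$, and replace $W$ by a component containing $Y$. Then lift by a direct sum map. We may thus assume that $W$ is simple, and that no proper torsion coset in $T$ contains $T_Y$.

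By Proposition \ref{equidim}, $\dim Y=\dim W-\dim T'$ and the fibers of $\res$ on $W$ have dimension $\dim W-\dim T$. Hence $T_Y$ is a component of a fiber of $T\to T'$, and the general $Y_t$ is a union of components of $W_t$. Put $Y^0=Y\cap W^0$. By Proposition \ref{foliation}(d), $Y^0$ is nonempty and meets every prime divisor of $Y$ which dominates $T_Y$.

Let $Y'$ be the closure of $f(Y)$; it has dimension $e$. The fibers of $(f,\res)$ on $W$ all have dimension ${\rm rk}\,K=\dim Y-e-\dim T_Y$. So the image of a prime divisor of $Y$ has codimension at most one in $Y'\times T_Y$, and dominates at least one of the factors. We conclude that
\begin{equation}
\label{dichotomy}
\mbox{every prime divisor of $Y$ either dominates $Y'$ or meets $Y^0$.}
\end{equation}

Choose finitely many generators $g$ of $\Oo(\MM)$, among them generators of $\Oo(\MM')$ and of $\Oo(\TT)$. Near a point of $Y^0$, Corollary \ref{leaves}(b) gives for each of them an expression
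\begin{equation}
\label{separate}
g=\sum_ia_i(x)b_i(z),
\end{equation}
with the $a_i$ linearly independent and the $b_i$ linearly independent. Each $b_i$ is a linear combination of restrictions of $g$ to leaves. By Corollary \ref{leaves}(a) it is algebraic over $\cc(Y')$. Let $E$ be the finite extension of $\cc(Y')$ generated by all the $b_i$, inside the field of meromorphic germs, and let $Y_1$ be the normalization of $Y$ in $\cc(Y)E$.

The $\xi_b$ preserve $E$ and kill the $a_i$. Some generalized Wronskian of the $b_i$ is nonzero, so each $a_i$ is an $E$-linear combination of horizontal derivatives of $g$. In particular it is a rational function on $Y_1$.

We claim that the $a_i$ and $b_i$ are regular on $Y_1$. It suffices to check this along each prime divisor $D$.

If $D$ dominates $Y'$, then all the elements of $E$ are regular along $D$. The horizontal derivatives of $g$ are integral over $\Oo(W)$ by Proposition \ref{regular}, so they are regular on $Y_1$. Hence the $a_i$ are regular along $D$ too.

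Otherwise the image of $D$ meets $Y^0$, by \eqref{dichotomy}. As it does not dominate $Y'$, near a general point it is given by $z_1=0$ in suitable coordinates \eqref{coordinates}. Near the corresponding point of $D$, coordinates on $Y_1$ are $(x,\tilde z)$, where $\tilde z$ is obtained by taking a root of $z_1$. The $a_i$ are killed by the $\xi_b$, so they are meromorphic functions of $x$ alone and have no pole along $D$. The $b_i$ are algebraic over $\cc(Y')$, so they are meromorphic functions of $\tilde z$ alone. Evaluating \eqref{separate} at suitable values of $x$ expresses them as linear combinations of holomorphic functions. This proves the claim.

Let $\Oo(F)$ be the algebra generated by all the $a_i$, and $\Oo(B)$ the algebra generated by all the $b_i$. They consist of functions of separate variables, so
$$
\Oo(Y)\subset\Oo(F)\otimes\Oo(B)\subset\Oo(Y_1).
$$
Thus $F\times B\to Y$ is finite and surjective. Functions from $\MM'$ depend only on $z$, and functions from $\TT$ only on $x$. So $f$ factors through $B$ and $\res$ factors through $F$. Finally $\dim B=e$, and by Proposition \ref{equidim} every fiber of $f$ on $Y$ has dimension $\dim Y-e=\dim F$. Hence $B\to Y'$ has finite fibers. \qed

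\subsection{Proof of Theorem \ref{main}(3)}
\label{sub-compact}
Suppose $U$ is projective. By part (1), $T$ is a single torsion point, so $Y=W$. Let $\Delta\subset Y'$ be the set of points near which $B\to Y'$ is not proper. By Zariski's main theorem, the normalization of $B$ is an affine open subset of a normal variety finite over $Y'$. So $\Delta$ is either empty or of pure codimension one.

The image of $\{x\}\times B$ in $W$ is closed, irreducible, of dimension $e$, and tangent to $H$. Its intersection with $W^0$, if nonempty, is a leaf, and every leaf arises in this way. Therefore, for every leaf, $\Delta$ is the set of points near which $f$ is not proper on the closure of that leaf.

The circle preserves $W^0$, by the proof of Proposition \ref{foliation}(d). It acts by isometries commuting with $f$, so it preserves $K$ and $H$ and permutes the leaves. Hence it preserves both $Y'$ and $\Delta$. By Corollary \ref{quaternionic} their components have even dimension, so $\Delta$ is empty. \qed

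\section{Strictness consequences}

We can now give the corrected form of the second part of Simpson's conjecture. The last assertion below addresses the question which closes \cite{weighttwo}, about the unipotent part of the local monodromy.

\begin{corollary}
\label{strictness}
Suppose $(L_1,L_1')$ and $(L_2,L_2')$ lie on the same irreducible component $Y$ of the closure of $\Gg_\tau$. Then there is a semisimple local system $L_3$ with $\res_U(L_3)=\res_U(L_1)$ and $(L_3,L_2')\in Y$.

For pairs in a dense open subset of $Y\times Y$, one can choose $L_3$ in the stratum, with $\Ff(L_3)=\Ff(L_2)$ in $M(V,s)$, and with local monodromy conjugate to that of $L_1$ along every boundary component.
\end{corollary}
\begin{proof}
Lift the two points to $(x_1,b_1)$ and $(x_2,b_2)$ in $F\times B$, and take the image of $(x_1,b_2)$. On each $\{x\}\times B$ the eigenvalues are fixed, so only finitely many local conjugacy classes occur. By constructibility there is a dense open subset of $F\times B$ which maps into $\Gg$, and on which the classes at $(x,b)$ are the generic ones for $\{x\}\times B$. For a general pair, both $(x_1,b_1)$ and $(x_1,b_2)$ lie in it.
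\end{proof}

When $\Ff$ is made from pullbacks, tensor products and duals, it is a morphism on the whole moduli space and $\Gg$ is closed. The only correction then needed is that $L_1$ and $L_2$ lie on a common irreducible component of $\Gg_\tau$.

In the compact case there is no part of weight two, and what remains is the semisimplicity of weight one.

\begin{corollary}
\label{poincare}
Let $g:V\to U$ be a morphism of smooth connected projective varieties, and let $Y$ be an irreducible component of $M(U,r)$. There is a finite surjective morphism $F\times B\to Y$ such that $g^*$ is the projection to $B$ followed by a finite morphism $B\to M(V,r)$. \qed
\end{corollary}

We have worked with the coarse moduli spaces, so $\Ff(L)$ is recorded only up to semisimplification. It would be interesting to know whether the extension classes in $\Ff(L)$ satisfy a strictness property of their own.

\end{document}
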